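\documentclass[11pt,a4paper]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\uin}{u_{\mathrm{in}}}
\newcommand{\pb}{\overline p}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}

\title{Nonconvergence of the Vanishing Viscosity Method for Strictly Hyperbolic Systems of Conservation Laws with Small H\"older Data}
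\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vanishing viscosity selects a unique solution of a one-dimensional strictly hyperbolic system when the data have small total variation. Whether it continues to do so for rougher data is a basic open question in the theory of conservation laws. We show that it does not. We treat a class of $3\times3$ systems, which contains an explicit system with a uniformly convex entropy, two genuinely nonlinear fields and one linearly degenerate field. We construct an arbitrarily small datum, H\"older continuous with every exponent below one, whose viscous solutions have a continuum of distinct limit points as the viscosity tends to zero. All these limits are continuous and conserve entropy. As in \cite{HWY}, we start from an exact singular solution and prescribe its unstable coordinate at the end of the evolution. Here the exact solution is a contact wave made of infinitely many resonant amplifiers. The unstable coordinate can be reset by arbitrarily small changes of the datum, and each change is felt only by sufficiently small viscosities. The proof uses no computer assistance.
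\end{abstract}

\section{Introduction}

This paper concerns the viscous approximation
\begin{equation}\label{visc}
u^\nu_t+f(u^\nu)_x=\nu u^\nu_{xx},\qquad u^\nu(x,0)=\uin(x),
\end{equation}
of a strictly hyperbolic system of conservation laws in one space dimension,
\begin{equation}\label{cl}
u_t+f(u)_x=0,\qquad u(x,0)=\uin(x).
\end{equation}
Bianchini and Bressan \cite{BB} proved that if $\uin$ has small total variation, then $u^\nu$ converges in $L^1_{\rm loc}$ as $\nu\to0$. The limits form a Lipschitz semigroup.

Our main result is that convergence can fail once the total variation is replaced by any H\"older norm of exponent below one. The class of fluxes is described in Assumption~\ref{asm} below.

\begin{theorem}[Nonconvergence of vanishing viscosity]\label{thm:main}
Let $f$ satisfy Assumption~\ref{asm}. Fix $\alpha\in(0,1)$, $\epsilon>0$, and any sequence of viscosities tending to zero. There is a compactly supported datum
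\[
\uin\in C^\infty(\R\setminus\{0\})\cap\bigcap_{\beta<1}C^\beta(\R),\qquad \|\uin\|_{C^\alpha}\le\epsilon,
\]
and there are pairwise distinct weak solutions $u_\xi$, $\xi\in[\frac12,3]$, of \eqref{cl} on $\R\times[0,1]$, such that:
\begin{enumerate}
\item Each $u_\xi$ is the uniform limit of the solutions $u^\nu$ of \eqref{visc} along a subsequence of the given viscosities.
\item Each $u_\xi$ lies in $C^\beta(\R\times[0,1])$ for every $\beta<1$, has $C^\alpha$ norm at most $\epsilon$, and satisfies $\eta(u_\xi)_t+\Phi(u_\xi)_x=0$ for every entropy pair $(\eta,\Phi)$.
\end{enumerate}
In particular, $u^\nu$ has no limit as $\nu\to0$, even in the sense of distributions.
\end{theorem}

The equation, the viscosity matrix and the datum are all fixed, and there is no forcing. Only the number $\nu$ varies.

Our starting point is the work of Hou, Wang and Yang \cite{HWY} on the Navier--Stokes equation, which builds on \cite{JS,ABC}. There an exact unforced solution with singular data has an unstable mode that leaves its symmetry class. The unstable coordinate is prescribed at the final time, and each value gives a solution with the same data. We carry this idea over to \eqref{cl}. The self-similar profile is replaced by a contact wave with infinitely many scales, whose instability can be computed by hand. To reach the viscous problem we need more than nonuniqueness: we must be able to reset the unstable coordinate again and again, without undoing earlier changes of the datum.

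\subsection{Vanishing viscosity solutions and the small BV theory}

An \emph{entropy pair} consists of smooth functions $(\eta,\Phi)$ with $D\eta\,Df=D\Phi$. For small total variation, the usual admissibility criteria all identify the semigroup of \cite{BB}; see \cite{BG,BD}. Bressan \cite[Open Problem 5]{Br} asks for an extension of the semigroup of vanishing viscosity solutions to a domain that contains functions of unbounded variation. Chen, Vasseur and Yu \cite{CVY} ask, for the $2\times2$ systems they study, whether the inviscid limit restores uniqueness among continuous solutions.

Theorem~\ref{thm:main} shows that, for general systems, the vanishing viscosity limit cannot be defined on any ball about a constant state in $C^\alpha$, $\alpha<1$, however small. The same holds for balls in $L^\infty$ and in the space of functions of finite $p$-variation, $p>1$, since a compactly supported $C^{1/p}$ function has finite $p$-variation. The exponents are sharp: $\alpha=1$ (with fixed compact support) and $p=1$ are covered by \cite{BB}.

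The $u_\xi$ are in particular distinct entropy solutions with one datum, as requested in \cite[Open Problem 6]{Br}. Nonuniqueness alone would still allow viscosity to choose one of the solutions. The theorem rules this out.

\subsection{Contact wave setting}

Let $f$ be smooth near $0\in\R^3$, with eigenvalues $\lambda_0<\lambda_1<\lambda_2$ of $Df$. Let $r_i$ and $\ell_i$ be dual bases of right and left eigenvectors of $Df(0)$, and put
\[
\Gamma_{ijl}=\ell_i\cdot D^2f(0)(r_j,r_l).
\]

\begin{assumption}[Structure of the flux]\label{asm}\leavevmode
\begin{enumerate}
\item The slowest field is linearly degenerate, and its integral curve through $0$ is a straight line.
\item $\Gamma_{102}\Gamma_{201}<0$.
\item $\Gamma_{111}\ne0$ or $\Gamma_{222}\ne0$; that is, one of the other two fields is genuinely nonlinear at $0$.
\end{enumerate}
\end{assumption}

After a Galilean change of frame we may assume $f(0)=0$ and $\lambda_0(0)=0$. Then
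\begin{equation}\label{line}
f(p\,r_0)=0\quad\text{for small }p .
\end{equation}
So every small profile $\pb(x)r_0$ is a stationary solution of \eqref{cl}, which we call a \emph{contact wave}. Under \eqref{visc} it evolves by the heat equation.

We extend $f$ to $\R^3$ with bounded derivatives of all positive orders, so that \eqref{visc} has a global solution $\cS^\nu\uin$. The viscous solutions that approximate $u_\xi$ stay near $0$, so the extension plays no role.

\paragraph{An example with a uniformly convex entropy.}
For $u=(u_0,u_1,u_2)$ near $0$ let
\[
\eta(u)=\tfrac12|u|^2-2u_0u_1u_2+\tfrac16(u_1^3+u_2^3),\qquad \eta_i=\partial_i\eta .
\]
Define rational functions $Y_1,Y_2$ and the flux by
\begin{equation}\label{example}
Y_1-\eta_0Y_2=\eta_1,\qquad \tfrac13Y_2-\eta_0Y_1=\eta_2,\qquad f=(Y_1Y_2,\,Y_1,\,Y_2).
\end{equation}
Then $\nabla\eta\cdot df=Y_1\,dY_1+\frac13Y_2\,dY_2$, so $\eta$ is an entropy with flux $\frac12Y_1^2+\frac16Y_2^2$. It is uniformly convex near $0$. The matrix $Df$ has rank two, so $\lambda_0\equiv0$, and $f$ vanishes on the $u_0$-axis. Finally,
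\[
f=\big(3u_1u_2,\ \ u_1+u_0u_2+\tfrac12u_1^2,\ \ 3u_2-3u_0u_1+\tfrac32u_2^2\big)+O(|u|^3).
\]
The speeds at $0$ are $0,1,3$, and $\Gamma_{102}=1$, $\Gamma_{201}=-3$, $\Gamma_{111}=1$, $\Gamma_{222}=3$. Assumption~\ref{asm} holds, and both faster fields are genuinely nonlinear.

\subsection{Instability of the contact wave and nonconvergence}

The theorem rests on two propositions. The first involves only the inviscid equation.

\begin{proposition}[An unstable family of exact solutions]\label{prop:family}
Let $\alpha\in(0,1)$ and $\epsilon,c_*>0$. There are a nonempty family $\cU$ of continuous weak solutions of $u_t+f(u)_x=0$ on $\R\times[0,1]$, and a real functional $\Xi$ that is continuous on the uniform closure of $\cU$, such that:
\begin{enumerate}
\item The members of $\cU$ are smooth for $x\ne0$ and supported in one compact set. They are bounded in $C^\beta$ for every $\beta<1$, and bounded by $\epsilon$ in $C^\alpha$.
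\item Each $u\in\cU$ can be written as $v(x,t)+q(x)r_0$. Here, for some $x_1\in\R$ and $g\in(0,1]$,
\begin{equation}\label{split}
\begin{aligned}
&v\text{ is a smooth compactly supported solution},\qquad v=0\text{ for }x\le x_1,\qquad |v|\le c_*,\\
&q\in C_c(\R),\qquad q=0\text{ for }x\ge x_1-g,\qquad |q|\le c_*g .
\end{aligned}
\end{equation}
\item For all $u\in\cU$, $\delta>0$ and $\xi\in[\frac12,3]$ there is $\widetilde u\in\cU$ with $\Xi(\widetilde u)=\xi$, such that $\widetilde u(\cdot,0)-u(\cdot,0)$ is bounded by $\delta$ and supported in $[0,\delta]$.
\end{enumerate}
\end{proposition}

The second says that each member of $\cU$, despite this instability, is the inviscid limit for its own datum.

\begin{proposition}[Inviscid limit next to a rough contact wave]\label{prop:limit}
There is $c_*>0$, depending only on $f$, such that \eqref{split} implies
\[
\cS^\nu\big(v(\cdot,0)+qr_0\big)\longrightarrow v+qr_0\qquad\text{uniformly on }\R\times[0,1]\text{ as }\nu\to0 .
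\]
\end{proposition}

\paragraph{Outline of the instability mechanism.}
The contact wave is a sum of oscillating packets that accumulate at $x=0$. Waves of the two faster families cross the packets from left to right. Because $\Gamma_{102}\Gamma_{201}<0$, each packet amplifies a narrow band of frequencies by a large factor. The amplified wave oscillates too fast to resonate with the next packet. However, on its way there, genuine nonlinearity turns part of it into a low-frequency pulse, which does resonate. In normalized units the amplitude $\xi_n$ that leaves the $n$th packet obeys
\begin{equation}\label{rec}
\xi_n\approx\xi_{n+1}^2+\sigma_n,
\end{equation}
where $\sigma_n$ measures a tiny seed placed in the datum in front of that packet. The recursion is expanding. Whatever finitely many seeds are already present, one more seed at an arbitrarily deep level can give the last amplitude any value in $[\frac12,3]$.

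\subsection{Organization of the paper}

The proof has four steps.
\begin{enumerate}
\item Prove Proposition~\ref{prop:limit}, and deduce Theorem~\ref{thm:main} from the two propositions (Section~\ref{sec:non}).
\item Rewrite \eqref{cl} as an evolution in space across the contact wave (Section~\ref{sec:frame}).
\item Compute the amplification by one packet and justify \eqref{rec} (Sections~\ref{sec:scales}--\ref{sec:cell}).
\item Prescribe the last amplitude, which proves Proposition~\ref{prop:family} (Section~\ref{sec:shoot}).
\end{enumerate}
Two energy arguments are deferred to the Appendix.

\subsection{Literature review}

\paragraph{Conservation laws beyond BV.}
For scalar equations, vanishing viscosity converges for all bounded data \cite{Kr}. For certain $2\times2$ systems, compensated compactness gives convergence along subsequences \cite{Di}. Uniqueness results for $2\times2$ systems with infinite variation appear in \cite{BMV,CFK}. In the negative direction, Bressan and Shen \cite{BS} found a $3\times3$ system with many solutions for bounded data. Chen, Vasseur and Yu \cite{CVY} built nonunique continuous solutions of $2\times2$ systems by convex integration. These two works do not address the viscous limit.

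\paragraph{Lack of selection and cascades.}
Vanishing diffusion can fail to converge for linear transport by a prescribed rough field in two or more dimensions \cite{CCS,HT}. For the forced planar Euler equation, see \cite{ACM}. The idea of interlacing viscosities with the scales of a construction, so that the limit oscillates, appears in \cite{CCS}. Cascades in which one unstable structure triggers a larger one were recently used to prove nonuniqueness for the unforced planar Euler equation by Choi \cite{Ch}, Coiculescu \cite{Co}, and Hou, Qin, Song and Zhang \cite{HQSZ}. Our chain of amplifiers has the same general architecture.

\paragraph{Resonance.}
Resonant triads in hyperbolic systems were studied by Majda and Rosales \cite{MR}, and Joly, M\'etivier and Rauch \cite{JMR} showed that they can destabilize $3\times3$ systems. Parametric resonance with oscillating H\"older coefficients goes back to \cite{CDS}, and it was combined with frequency conversion to give linear nonuniqueness in \cite{CJS}. The production of a low-frequency pulse by a high-frequency packet is known in acoustics \cite{We}. We also use a quadratic normal form as in \cite{Sh}, and the bootstrap from low to high norms of \cite{GS}.

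\subsection{Notations}

Constants $c,C>0$ and those implicit in $O(\cdot)$ depend only on $f$ and on a fixed cutoff $\chi$, unless a subscript says otherwise. From Section~\ref{sec:frame} on, Sobolev and Lebesgue norms are taken in the time variable, $\|\cdot\|$ is the $L^2$ norm, and $\widehat h(\omega)=\int e^{-\ii\omega t}h(t)\,dt$.

\section{Nonconvergence Based on Unstable Contact Waves}\label{sec:non}

\subsection{Inviscid limit next to a rough contact wave}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Let $0<\nu\le1$, let $u^\nu$ be the viscous solution, and put $q^\nu=e^{\nu t\partial_x^2}q$ and $w=u^\nu-v-q^\nu r_0$. Then $w(\cdot,0)=0$ and
\begin{equation}\label{weq}
w_t+(Df(v)w)_x-\nu w_{xx}=\nu v_{xx}-R_x,\qquad R=f(v+q^\nu r_0+w)-f(v)-Df(v)w .
\end{equation}
By \eqref{line} we have $|f(v+q^\nu r_0)-f(v)|\le C|q^\nu||v|$. Hence
\begin{equation}\label{Rbound}
|R|\le C(|q^\nu|+|w|)|w|+C|q^\nu||v| .
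\end{equation}
Also $|q^\nu|\le c_*g$ everywhere, and $|q^\nu|\le Ce^{-g^2/(16\nu)}$ for $x\ge x_1-g/2$. Below, $C_v$ may depend on $v$ and $g$ but not on $\nu$.

\smallskip\noindent\textbf{Step 1: Weighted energy.}
Let $\Sigma=\sum_i\ell_i(v)^T\ell_i(v)$, where $\ell_i(v)$ are left eigenvectors of $Df(v)$. Then $\Sigma$ is uniformly positive definite and $\Sigma Df(v)$ is symmetric. For $x\le x_1$ we have $\Sigma Df(v)\ge0$, because $v=0$ there and $0=\lambda_0(0)<\lambda_1(0)<\lambda_2(0)$. For a small constant $\vartheta>0$ set
\[
\rho=\min\{(x_1-x)_+,\,g\},\qquad \varphi=\frac{\vartheta\rho^2}{1+t},\qquad E(t)=\int e^{\varphi/\nu}\,w\cdot\Sigma w\,dx .
\]
Differentiate $E$ and integrate by parts. The transport term in \eqref{weq} contributes
\[
\nu^{-1}\int e^{\varphi/\nu}\varphi_x\,w\cdot\Sigma Df(v)w\,dx+O(C_vE).
\]
The integral is nonpositive, since $\varphi_x\le0$ and $\varphi_x=0$ for $x\ge x_1$. We treat the other terms by Young's inequality, using $\varphi=0$ on the support of $v$. This gives
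\[
E'+c\nu\int e^{\varphi/\nu}|w_x|^2\le\frac1\nu\int e^{\varphi/\nu}\Big[(c\varphi_t+C\varphi_x^2)|w|^2+C|R|^2\Big]+C_v(E+\nu^2).
\]
We have $\varphi_t\le-\vartheta\rho^2/4$ and $\varphi_x^2\le4\vartheta^2\rho^2$. Fix $\vartheta$ so that $c\varphi_t+C\varphi_x^2\le-c'\rho^2$ with $c'>0$.

Now insert \eqref{Rbound}. For $x\le x_1-g/2$ we have $|q^\nu|\le2c_*\rho$, so the term $|q^\nu|^2|w|^2$ is absorbed by $-c'\rho^2|w|^2$ if $c_*$ is small. For $x\ge x_1-g/2$ the function $q^\nu$ is exponentially small, and all terms containing it contribute at most $C_v(E+\nu^2)$. For the quartic term, $\|w\|_\infty^2\le2\|w\|_{L^2}\|w_x\|_{L^2}$ gives
\[
\frac C\nu\int e^{\varphi/\nu}|w|^4\le\frac C\nu\|w_x\|_{L^2}E^{3/2}\le c\nu\|w_x\|_{L^2}^2+C\nu^{-3}E^3 .
\]
Thus $E'\le C_v(E+\nu^2)+C\nu^{-3}E^3$ and $E(0)=0$. For small $\nu$, a continuity argument gives $E\le C_v\nu^2$ on $[0,1]$.

\smallskip\noindent\textbf{Step 2: Uniform convergence.}
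The flux $Df(v)w+R$ is bounded by $C|w|+C|q^\nu||v|$, so its $L^2$ norm is at most $C_v\nu$. The operator $\partial_xe^{\nu t\partial_x^2}$ maps $L^2$ to $L^\infty$ with norm $C(\nu t)^{-3/4}$. Duhamel's formula for \eqref{weq} then gives $\|w\|_\infty\le C_v\nu^{1/4}$. Finally, $q^\nu\to q$ uniformly.
\end{proof}

\subsection{Nonconvergence of the viscous solutions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c_*$ from Proposition~\ref{prop:limit} and $\cU,\Xi$ from Proposition~\ref{prop:family}. Since $f$ is Lipschitz, Duhamel's formula and Gronwall's inequality give, for each fixed $\nu$, a constant $C_\nu\ge1$ such that
\begin{equation}\label{fixednu}
\|\cS^\nu h-\cS^\nu\widetilde h\|_{L^\infty(\R\times[0,1])}\le C_\nu\|h-\widetilde h\|_{L^\infty}.
\end{equation}
Choose $\xi^{(j)}\in[\frac12,3]$ so that every point of this interval is a subsequential limit. Start with $u^{(1)}\in\cU$ satisfying $\Xi(u^{(1)})=\xi^{(1)}$.

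Given $u^{(j)}$, Proposition~\ref{prop:limit} provides a member $\nu_j$ of the given sequence, later than those already chosen, with
\[
\|\cS^{\nu_j}u^{(j)}(\cdot,0)-u^{(j)}\|_\infty\le2^{-j}.
\]
Then apply part 3 of Proposition~\ref{prop:family} with $\delta=2^{-j}/\max_{i\le j}C_{\nu_i}$. It gives $u^{(j+1)}\in\cU$ with $\Xi(u^{(j+1)})=\xi^{(j+1)}$.

The data $u^{(j)}(\cdot,0)$ converge uniformly to a function $\uin$. By parts 1 and 3 of Proposition~\ref{prop:family}, it has the stated support and regularity. Moreover, $\|\uin-u^{(j)}(\cdot,0)\|_\infty\le2^{1-j}/C_{\nu_j}$, so \eqref{fixednu} yields
\begin{equation}\label{close}
\|\cS^{\nu_j}\uin-u^{(j)}\|_\infty\le3\cdot2^{-j}.
\end{equation}

Fix $\xi\in[\frac12,3]$. By the Arzel\`a--Ascoli theorem there is a subsequence along which $\xi^{(j)}\to\xi$ and $u^{(j)}$ converges uniformly to some $u_\xi$. By \eqref{close}, $\cS^{\nu_j}\uin$ has the same limit. Each $u^{(j)}$ is continuous and is smooth off one line, so it satisfies the conservation laws and all entropy equalities in distributions. These identities and the H\"older bounds pass to $u_\xi$, and $u_\xi(\cdot,0)=\uin$. Finally $\Xi(u_\xi)=\xi$, so the $u_\xi$ are distinct.
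\end{proof}

\begin{remark}[Scope]
The straightness of the contact curve is used only to make the contact waves an invariant class for \eqref{visc}, but there it is essential to our proof. We make no claim about $2\times2$ systems, about gas dynamics, or about physical viscosity matrices. We also do not describe $u^\nu$ for viscosities other than the $\nu_j$.
\end{remark}

\section{A Framework for Evolution in Space}\label{sec:frame}

\subsection{Characteristic coordinates}

Straighten the integral curves of the slowest field. This gives coordinates $u=U(z,p)$, $z\in\R^2$, $p\in\R$, in which $\partial_pU$ is an eigenvector for $\lambda_0$, with $U(0,p)=pr_0$ and $\partial_{z_i}U(0,0)=r_i$. By linear degeneracy, $\lambda_0=\lambda(z)$ does not depend on $p$. For classical solutions, \eqref{cl} becomes
\begin{equation}\label{triang}
z_t+B(z,p)z_x=0,\qquad p_t+\lambda(z)p_x+b(z,p)\cdot z_x=0,
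\end{equation}
where $B(0,0)=\operatorname{diag}(\lambda_1(0),\lambda_2(0))$, $b(0,0)=0$ and $\lambda(0)=0$.

Let $M=(B-\lambda)^{-1}$. Its eigenvalues at the origin are $\mu_i=1/\lambda_i(0)$, and $\mu:=\mu_1-\mu_2>0$. We label the slow characteristics by their initial position $s$, and let $J$ be the Jacobian $\partial x/\partial s$. Put $y=(p,\log J)$, and let $\cC(z,p)$ be the matrix with rows $b^TM$ and $-(\nabla\lambda)^TM$. For a given profile $\pb$ we study
\begin{equation}\label{side}
z_s+\cM z_t=F,\qquad \cM=JM(z,p),\qquad y_t=\cC(z,p)z_t,\qquad y(s,0)=\overline y(s):=(\pb(s),0).
\end{equation}
Here $s$ is the evolution variable and $t\in\R$. For each $s$, the last two relations determine $y$ from $z(s,\cdot)$. The source $F$ is only a device for producing initial data. It will always vanish for $t\ge0$, and on the intervals where $\pb$ oscillates.

Let $z$ be a small smooth solution, and define for $t\ge0$
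\begin{equation}\label{back}
X(s,t)=s+\int_0^t\lambda(z(s,t'))\,dt',\qquad u(X(s,t),t)=U(z,p)(s,t).
\end{equation}
For $t\ge0$, \eqref{side} gives $J_t=\nabla\lambda\cdot z_s$, so $X_s=J$. The operators $\partial_t+\lambda\partial_x$ and $\partial_x$ therefore become $\partial_t$ and $J^{-1}\partial_s$, and \eqref{side} is exactly \eqref{triang}. Thus $u$ solves \eqref{cl} with the datum $U(z(x,0),\pb(x))$.

Put $c_0=\mu_2/2$, $C_0=2\mu_1$ and $\overline s=1+1/c_0$. We only use $0<s\le\overline s$, and functions $z(s,\cdot)$ supported in the fixed interval $[-1,C_0\overline s]$. Suppose $|\pb|$ and $\|z\|_{H^3}$ are at most a small constant $\delta_0$. The equation for $y$ and its derivatives then give, by Gronwall's inequality in $t$ and the Moser estimates,
\begin{equation}\label{yest}
\begin{gathered}
\|y-\overline y\|_\infty\le C\|z\|_{H^1},\qquad \|y_t\|_{H^{r-1}}\le C_r\|z\|_{H^r}\quad(r\ge1),\\
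\|y_s-\overline y_s\|_\infty\le C(1+|\pb'|)\|z\|_{H^3}+C\|F\|_{H^3}.
\end{gathered}
\end{equation}
For the last bound, use $(y_s)_t=\cC z_{st}+(\partial_z\cC\,z_s+\partial_p\cC\,p_s)z_t$ and $z_s=F-\cM z_t$.

\begin{lemma}[Local theory]\label{lem:local}
Let $\pb,F,h$ be smooth, with $|\pb|\le\delta_0$ and $\|h\|_{H^3}<\delta_0$. Then \eqref{side} has a unique smooth solution with $z(s_0)=h$, which continues as long as $\|z\|_{H^3}\le\delta_0$. Moreover:
\begin{enumerate}
\item $z$ vanishes outside the set reached from the supports of $h$ and $F$ by forward lines with $dt/ds\in[c_0,C_0]$.
\item $z$ depends continuously on $(h,F)$ in $H^1$.
\item The restriction of $z$ to $t\le0$ depends only on the restrictions of $h$ and $F$ to $t\le0$.
\end{enumerate}
\end{lemma}

The next lemma shows that high norms grow only when the $L^2$ norm does.

\begin{lemma}[High norms]\label{lem:high}
Let $k\ge1$. Suppose that on $[s_0,s]$ we have $|\pb'|\le k$, $|\pb''|\le k^2$, $k\|z\|_{H^3}\le\delta_0$ and $\|F\|_{H^3}\le1$. Then
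\[
\|z(s)\|_{H^3}\le C\Big(\|z(s_0)\|_{H^3}+k\sup_{[s_0,s]}\|F\|_{H^3}+k^6\sup_{[s_0,s]}\|z\|\Big).
\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}.

\subsection{The linearized operator}

Let $P(z,p)$ be a smooth matrix whose rows are left eigenvectors of $M$, with $P(0,0)=I$. Put
\[
D(p)=P(0,p)M(0,p)P(0,p)^{-1}=\operatorname{diag}(\mu_1(p),\mu_2(p)),\qquad A(p)=\partial_pP(0,p)\,P(0,p)^{-1}.
\]
Multiplying the rows of $P$ by functions of $p$, we arrange that $A$ has zero diagonal. The variable $\zeta=P(0,\pb(s))z$ equals $z$ wherever $\pb=0$, and it satisfies
\begin{equation}\label{zeta}
\zeta_s+D(\pb)\zeta_t-\pb'A(\pb)\zeta=F+\cN,\qquad \cN=-P(0,\pb)\big(\cM-M(0,\pb)\big)z_t .
\end{equation}
By \eqref{yest},
\begin{equation}\label{Nest}
\|\cN\|_{H^r}\le C\|z\|_{H^{r+1}}^2,\qquad r=0,1,2 .
\end{equation}

\begin{lemma}[Sign of the coupling]\label{lem:sign}
At the origin, $A_{12}A_{21}=-\Gamma_{102}\Gamma_{201}/(\lambda_1-\lambda_2)^2>0$.
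\end{lemma}

\begin{proof}
By the definition of \eqref{triang},
\[
Df(U)\,\partial_{z_j}U=\sum_iB_{ij}\,\partial_{z_i}U+b_j\,\partial_pU,\qquad Df(U)\,\partial_pU=\lambda\,\partial_pU .
\]
Differentiate the first identity in $p$ and the second in $z_j$, evaluate at the origin, and apply $\ell_i$ with $\{i,j\}=\{1,2\}$. With $e=\ell_i\cdot\partial_p\partial_{z_j}U$ we get
\[
\Gamma_{i0j}+\lambda_ie=\lambda_je+\partial_pB_{ij},\qquad \Gamma_{i0j}+\lambda_ie=0 .
\]
Hence $\partial_pB_{ij}=\Gamma_{i0j}\lambda_j/\lambda_i$ and $\partial_pM_{ij}=-\Gamma_{i0j}/\lambda_i^2$. Differentiating $M=P^{-1}DP$ gives $\partial_pM_{ij}=(\mu_i-\mu_j)A_{ij}$. The formula follows.
\end{proof}

After rescaling $r_0$ and $r_2$, we may therefore assume
\begin{equation}\label{norm}
A_{12}(0)=A_{21}(0)=2 .
\end{equation}

\subsection{The quadratic terms}

Set $\kappa_i=\mu_i^2\Gamma_{iii}$. By Assumption~\ref{asm}, $(\kappa_1,\kappa_2)\ne(0,0)$. The following change of unknown moves the derivative in the quadratic terms to the outside. This will let us estimate the low frequencies generated by a rapidly oscillating wave.

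\begin{lemma}[Normal form]\label{lem:nf}
There are a smooth vector $\gamma(p)$ and an $\R^2$-valued quadratic form $\cQ(p;\zeta)$, smooth in $p$, such that $w=\zeta-\gamma(\pb)\zeta_1\zeta_2$ satisfies
\begin{equation}\label{nf}
w_s+D(\pb)w_t-\pb'A(\pb)w=F+\partial_t\cQ(\pb;\zeta)+\cR,
\end{equation}
\begin{equation}\label{Rest}
\|\cR\|_{L^1}\le C|\pb'|\,\|z\|^2+C\|z\|_{H^1}^3+C\big(|z(s,0)|+\|F\|\big)\|z\|_{H^1}.
\end{equation}
The coefficient of $\zeta_i^2$ in $\cQ_i(0;\zeta)$ is $\kappa_i/2$.
\end{lemma}

\begin{proof}
Integrating the equation for $y$ gives $y-\overline y=\cC(0,\pb)z+O(|z(s,0)|+\|z\|_{H^1}^2)$. Hence, for smooth vectors $\gamma_{jl}$,
\[
\cN=\sum_{j,l}\gamma_{jl}(\pb)\,\zeta_j\partial_t\zeta_l+O\big((|z(s,0)|+\|z\|_{H^1}^2)|z_t|\big).
\]
The sum equals $(\gamma_{12}-\gamma_{21})\zeta_1\partial_t\zeta_2$ plus the time derivative of $\frac12\gamma_{11}\zeta_1^2+\frac12\gamma_{22}\zeta_2^2+\gamma_{21}\zeta_1\zeta_2$. By \eqref{zeta},
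\[
\partial_s(\zeta_1\zeta_2)=(\mu_1-\mu_2)(\pb)\,\zeta_1\partial_t\zeta_2-\mu_1(\pb)\,\partial_t(\zeta_1\zeta_2)+O\big(|\pb'||\zeta|^2+(|F|+|\cN|)|\zeta|\big).
\]
The choice $\gamma=(\gamma_{12}-\gamma_{21})/(\mu_1-\mu_2)$ thus removes the term $\zeta_1\partial_t\zeta_2$. It adds only multiples of $\zeta_1\zeta_2$ to $\cQ$, and the errors obey \eqref{Rest}.

It remains to compute the $i$th component of $\gamma_{ii}(0)$. Since $b(0,0)=0$, at the origin $\cC z=(0,-\sum_j\mu_jz_j\partial_{z_j}\lambda)$. The coefficient of $z_i$ in $\cM_{ii}$ is therefore
\[
-\mu_i^2\,\partial_{z_i}\lambda+\partial_{z_i}(\lambda_i-\lambda)^{-1}=-\mu_i^2\,\partial_{z_i}\lambda_i=-\kappa_i .
\]
By the sign in the definition of $\cN$, the required component is $\kappa_i$.
\end{proof}

\section{Proof of Proposition~\ref{prop:family}}

\subsection{Scales and the contact wave}\label{sec:scales}

Let $n_0$ be large. For $n\ge n_0$ set
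\[
k_n=e^{n!},\qquad d_n=k_{n-1}^{-2},\qquad L_n=k_{n-1}^{-3},\qquad \Lambda_n=k_{n-2},\qquad a_n=k_{n+2}^{-1},\qquad s_n=\sum_{j\ge n}d_j .
\]
A number $N_n\in[(n+3)!,\,2(n+3)!]$ will be fixed in Lemma~\ref{lem:profile}. Put $\varepsilon_n=N_n/(k_nL_n)$. For every fixed $C$ and all large $n$,
\begin{equation}\label{hier}
N_n^C\le\Lambda_n,\qquad k_n^C\le k_{n+1},\qquad k_{n+1}^Ca_n\le1,\qquad k_{n+1}^Ca_{n+1}\le a_n^2 .
\end{equation}
We use these inequalities without further mention.

The $n$th \emph{cell} is $[s_{n+1},s_n]$. With $s_n^*=s_n-L_n$, it consists of the \emph{gap} $[s_{n+1},s_n^*]$, of length $g_n=d_n-L_n$, and the \emph{amplifier} $[s_n^*,s_n]$. Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$, and define
\begin{equation}\label{pump}
\pb(s)=\sum_{n\ge n_0}\varepsilon_n\,\chi\Big(\frac{s-s_n^*}{L_n}\Big)\sin\big(k_n(s-s_n^*)\big).
\end{equation}
The $n$th term has $C^\beta$ norm at most $CN_nk_{n-1}^3k_n^{\beta-1}$, which is summable for each $\beta<1$. So $\pb\in C^\beta$, and its norm tends to zero as $n_0\to\infty$. In cell $n$,
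\[
|\pb'|\le k_n,\qquad |\pb''|\le k_n^2,\qquad \int|\pb'|\,ds\le CN_n .
\]

In the next two subsections we work in cell $n$ and drop the index $n$ from $k,d,L,g,\Lambda,N,\varepsilon$ and $s^*$. We put
\[
G(s)=\varepsilon k\int_{s_{n+1}}^s\chi\Big(\frac{s'-s^*}L\Big)ds',\qquad \omega_0=\frac k\mu,\qquad \cB=\big\{\omega:\ \big||\omega|-\omega_0\big|\le\Lambda/L\big\}.
\]
Thus $G=0$ in the gap and $G(s_n)=N$. Note that $\Lambda/L\ll k$.

\subsection{Linear amplification}

After a Fourier transform in $t$, the linear part of \eqref{zeta} is the ordinary differential equation
\[
\widehat\zeta\,'=\big(-\ii\omega D(\pb)+\pb'A(\pb)\big)\widehat\zeta .
\]
Let $T_\omega(s,s')$, $s\ge s'$, be its propagator.

\begin{lemma}[Transfer matrix]\label{lem:transfer}\leavevmode
\begin{enumerate}
\item $|T_\omega(s,s')|\le Ce^{G(s)-G(s')}$ for all $\omega$, and $|T_\omega(s,s')|\le C$ for $\omega\notin\cB$.
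\item For $\omega\in\cB$ we have $T_\omega(s_n,s^*)=E_\omega\big(R_\omega+O(N^2\Lambda^{-1}e^N)\big)$. Here $E_\omega$ is diagonal and unitary, and $R_\omega$ preserves the form $|Z_1|^2-|Z_2|^2$.
\item If $|\omega-\omega_0|\le1/(N^2L)$, then every entry of $R_\omega$ equals $\frac12e^N+O(e^N/N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the gap the propagator is diagonal and unitary, so we consider the amplifier. By complex conjugation we may assume $\omega\ge0$. Put
\[
\rho=s-s^*,\qquad \phi_i=\omega\int_{s^*}^s\mu_i(\pb)\,ds',\qquad \phi=\phi_1-\phi_2,\qquad Z_i=e^{\ii\phi_i}\widehat\zeta_i .
\]
Then $Z_1'=\pb'A_{12}e^{\ii\phi}Z_2$ and $Z_2'=\pb'A_{21}e^{-\ii\phi}Z_1$. By \eqref{norm}, for $i\ne j$,
\[
\pb'A_{ij}(\pb)=2\varepsilon k\chi(\rho/L)\cos k\rho+O(\varepsilon/L+\varepsilon^2k).
\]
Up to a matrix whose norm has integral $O(\varepsilon N)$, the coefficient of the system is thus $\cA_++\cA_-$, where
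\[
\cA_\pm=\varepsilon k\chi(\rho/L)\begin{pmatrix}0&e^{\ii\Psi_\pm}\\ e^{-\ii\Psi_\pm}&0\end{pmatrix},\qquad \Psi_\pm=\phi\pm k\rho .
\]

Suppose $\omega\ge2\omega_0$. Then $|\Psi_\pm'|\ge c\omega$ and $|\Psi_\pm''|\le C\varepsilon k\omega$. One integration by parts shows that the primitives of $\cA_\pm$ are $O(\varepsilon N)$.

Suppose $\omega\le2\omega_0$. The primitive of $\pb$ is $O(\varepsilon/k)$, so $\phi=\mu\omega\rho+O(\varepsilon N)$. We replace $\Psi_\pm$ by $(\mu\omega\pm k)\rho$, at a cost of $O(\varepsilon N^2)$ in the integral of the norm. The primitive of $\cA_+$ is then $O(\varepsilon)$. That of $\cA_-$ is $O(N/\Lambda)$ unless $\omega\in\cB$.

Let $\cA^{\rm r}=\cA_-$ if $\omega\in\cB$, and $\cA^{\rm r}=0$ otherwise. Let $H$ be the primitive of $\cA_++\cA_--\cA^{\rm r}$ that vanishes at $\rho=0$. Since $\varepsilon\le1/\Lambda$, in all cases $|H|\le CN/\Lambda$. The substitution $Z=(I+H)\widetilde Z$ gives
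\[
\widetilde Z'=(\cA^{\rm r}+\mathcal E)\widetilde Z,\qquad \int|\mathcal E|\,ds\le CN^2/\Lambda .
\]
We have $|\cA_-|=G'$, and the flow of $\cA_-$ preserves $|Z_1|^2-|Z_2|^2$. Let $R_\omega$ be this flow across the amplifier. Parts 1 and 2 follow from Duhamel's formula and Gronwall's inequality.

In part 3 we have $|\Psi_-|\le CN^{-2}$. So $\cA_-$ differs from $G'\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ by a matrix whose norm has integral $O(1/N)$. The flow of $G'\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ across the amplifier has entries $\cosh N$ and $\sinh N$.
\end{proof}

The pulse that will arrive at the amplifier is, to leading order, a multiple of
\begin{equation}\label{pulse}
\Upsilon(\omega)=\frac{\ii\omega g}4\big(\kappa_1e^{-\ii\omega\mu_1g},\ \kappa_2e^{-\ii\omega\mu_2g}\big).
\end{equation}
Define $\Theta_n>0$ and a real-valued function $\psi_n$ by
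\begin{equation}\label{psi}
\Theta_n\widehat\psi_n(\omega)=\mathbf 1_\cB(\omega)\,T_\omega(s_n,s^*)\Upsilon(\omega),\qquad \|\psi_n\|=1 .
\end{equation}

\begin{lemma}[Output profile]\label{lem:profile}
Let $\mathfrak m=kd\,e^NL^{-1/2}$. Then
\begin{equation}\label{Theta}
c\,\mathfrak m/N\le\Theta_n\le C\mathfrak m\sqrt\Lambda,\qquad \big|\|\psi_{n,i}\|^2-\tfrac12\big|\le\Lambda^{-1/4}\quad(i=1,2).
\end{equation}
One can choose $N=N_n$ so that $\Theta_na_{n+1}^2=a_n$. With this choice,
\begin{equation}\label{gain}
a_{n+1}^2e^N\le a_n,\qquad a_{n+1}^2\mathfrak m\le CNa_n .
\end{equation}
\end{lemma}

\begin{proof}
The upper bound follows from $|\Upsilon|\le Ckd$ on $\cB$ and $|\cB|\le C\Lambda/L$. On the interval $|\omega-\omega_0|\le1/(N^2L)$, Lemma~\ref{lem:transfer} shows that the first component of $T_\omega\Upsilon$ has modulus $\frac12e^N|\Upsilon_1+\Upsilon_2|+O(kd\,e^N/N)$. Also
\[
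|\Upsilon_1+\Upsilon_2|^2=(\omega g/4)^2\big(\kappa_1^2+\kappa_2^2+2\kappa_1\kappa_2\cos\mu\omega g\big).
\]
The mean of the cosine over this interval is $O(N^2L/g)=o(1)$. Since $\kappa_1^2+\kappa_2^2>0$, the lower bound follows.

Replacing $T_\omega$ by $E_\omega R_\omega$ in \eqref{psi} changes the right side in $L^2$ by at most $CN^2\Lambda^{-1/2}\mathfrak m\le CN^3\Lambda^{-1/2}\Theta_n$. The squared norms of the two components of $R_\omega\Upsilon$ on $\cB$ differ by at most $Ce^{-2N}\Lambda\mathfrak m^2$. This proves the second estimate in \eqref{Theta}.

Since $\mathfrak m=k_nk_{n-1}^{-1/2}e^N$, we have $e^N\le\Theta_n\le k_ne^N$. The number $\Theta_n$ is continuous in $N$. It lies below $a_n/a_{n+1}^2=\exp(2(n+3)!-(n+2)!)$ at $N=(n+3)!$, and above it at $N=2(n+3)!$. The intermediate value theorem gives $N_n$, and \eqref{gain} follows.
\end{proof}

\subsection{Passage through one cell}\label{sec:cell}

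With $\tau=k_n^{-2}$, the \emph{seed} in cell $n$ is the source
\begin{equation}\label{seed}
F_n(s,t)=\frac{g\,a_{n+1}^2}{4\tau^2}\,\partial_t\Big[\chi\Big(\frac{s-s_{n+1}}\tau\Big)\chi\Big(\frac{-t}\tau\Big)\Big]\,(\kappa_1,\kappa_2).
\end{equation}
It is supported at the start of the gap, at negative times.

\begin{definition}[Admissible signals]\label{def:adm}
The \emph{coordinate} of $h$ at level $n$ is $\xi=\langle h,\psi_n\rangle/a_n$. A smooth function $h$ supported in $[0,C_0s_n]$ is \emph{admissible at level $n$} if
\[
\|h\|_{H^3}\le k_n^7a_n,\qquad \sup_{|\omega|\le2k_{n-1}/\mu}|\widehat h(\omega)|\le\Lambda_n^2a_n^2,\qquad \|h-\xi a_n\psi_n\|\le\Lambda_n^{-1/4}a_n .
\]
\end{definition}

The zero function is admissible. The second condition says that the signal has almost no content at the frequencies that the next amplifier can amplify.

\begin{proposition}[The recursion]\label{prop:cell}
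Let $n$ be large. Let $h$ be admissible at level $n+1$ with coordinate $|\xi|\le3$, and let $\sigma\in[-4,0]$. The solution of \eqref{side} with $z(s_{n+1})=h$ and $F=\sigma F_n$ exists on cell $n$, where $\|z\|_{H^3}\le k_{n+1}^{25}a_n$. The signal $z(s_n)$ is admissible at level $n$, and its coordinate $\xi'$ satisfies
\[
|\xi'-\xi^2-\sigma|\le\tfrac1{10}.
\]
\end{proposition}

\begin{proof}
Write $a=a_{n+1}$, $K=k_{n+1}^8$ and $\theta=a^2e^N$, so that $\theta\le a_n$. We have $\|F\|_{H^3}\le Ck^{12}a^2\le Ka^2$. Since $\Lambda_{n+1}=k_{n-1}$, admissibility and \eqref{Theta} give
\begin{equation}\label{input}
|\widehat h(\omega)|\le k_{n-1}^2a^2\quad(|\omega|\le2\omega_0),\qquad \|h_i\|^2=\tfrac12\xi^2a^2+O(k_{n-1}^{-1/4}a^2).
\end{equation}
The function $h$ is supported in $[0,C\tau]$. By Lemma~\ref{lem:local}, $z(s,\cdot)$ is supported in $[-\tau,C_0s]$, and it vanishes for $t\le0$ once $s\ge s_{n+1}+C\tau$. In particular, it vanishes for $t\le0$ on the amplifier.

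\smallskip\noindent\textbf{Step 1: Existence and rough bounds.}
We bootstrap the estimate
\begin{equation}\label{boot}
\|z(s)\|_{H^3}\le Ka+K^3a^2e^{G(s)},
\end{equation}
which holds strictly at $s_{n+1}$. Its right side is at most $2K^3a_n$, so Lemmas~\ref{lem:local} and~\ref{lem:high} apply while it holds.

Use Duhamel's formula for \eqref{zeta} and part 1 of Lemma~\ref{lem:transfer}. The frequencies of $h$ outside $\cB$ contribute $Ca$ to $\|z(s)\|$. By \eqref{input}, those in $\cB$ contribute at most $Ka^2e^{G(s)}$. By \eqref{Nest} and \eqref{boot},
\[
e^{-G(s')}\|\cN(s')\|\le C(K^2a^2+K^6a^2\theta)\le CK^2a^2,
\]
and $F$ obeys the same bound. Therefore
\begin{equation}\label{L2}
\|z(s)\|\le Ca+CK^2a^2e^{G(s)}.
\end{equation}
Lemma~\ref{lem:high} now gives
\[
\|z(s)\|_{H^3}\le C\big(k_{n+1}^7a+kKa^2+k^6a+k^6K^2a^2e^{G(s)}\big).
\]
This is at most half the right side of \eqref{boot}. So the solution crosses the cell, and \eqref{boot} and \eqref{L2} hold throughout. Using $a^2e^{G}\le\theta$, we deduce
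\begin{equation}\label{sq}
e^{-G(s)}\|z(s)\|^2\le Ca^2,\qquad e^{-G(s)}\|z(s)\|_{H^3}^3\le a^2 .
\end{equation}
Outside $\cB$ the propagator is bounded, so the same Duhamel formula also gives
\begin{equation}\label{off}
\|\mathbf 1_{\cB^c}\,\widehat\zeta(s)\|\le C\big(a+Ka^2+K^6a_n^2\big)\le a_n^{3/2}.
\end{equation}

\smallskip\noindent\textbf{Step 2: Formation of the pulse in the gap.}
Here $\pb=0$, $\zeta=z$ and $\|z\|_{H^3}\le2Ka$. Put $\rho=s-s_{n+1}$ and $z_i^0(s,t)=h_i(t-\mu_i\rho)$. By \eqref{zeta} and \eqref{Nest},
\[
\|z-z^0\|_{H^1}\le CK^2a^2 .
\]
Since $z^0(s,0)=0$, we get $|z(s,0)|\le CK^2a^2$, and \eqref{Rest} gives $\|\cR\|_{L^1}\le Ca^2$. Also $\|\cQ(0;z)-\cQ(0;z^0)\|_{L^1}\le CK^2a^3$.

Let $|\omega|\le2\omega_0$. By \eqref{input}, $|\widehat w(s_{n+1},\omega)|\le Ck_{n-1}^2a^2$. Integrating \eqref{nf} over the gap therefore yields
\[
e^{\ii\omega\mu_ig}\,\widehat w_i(s^*,\omega)=\int_0^ge^{\ii\omega\mu_i\rho}\Big(\widehat F_i+\ii\omega\,\widehat{\cQ_i(0;z^0)}\Big)d\rho+O(k_{n-1}^2a^2).
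\]
There are four contributions to the integral.
\begin{itemize}
\item The term $\frac12\kappa_i(z_i^0)^2$ has the same phase as the propagator. It gives $\frac\ii2\omega g\kappa_i\widehat{h_i^2}(\omega)$. Since $h$ is supported in $[0,C\tau]$ and $k^2\tau=1$, this equals $\frac\ii2\omega g\kappa_i\|h_i\|^2+O(a^2)$.
\item The term $(z_j^0)^2$, $j\ne i$, gives a multiple of $\ii\omega\widehat{h_j^2}(\omega)\int_0^ge^{\ii\omega(\mu_i-\mu_j)\rho}d\rho$, which is $O(a^2)$.
\item The product $z_1^0z_2^0$ vanishes for $\rho\ge C\tau$, when the two supports have separated. It gives $O(k\tau a^2)$.
\item By \eqref{seed}, the source gives $\frac\ii4\omega g\kappa_i\sigma a^2(1+O(k\tau))=\frac\ii4\omega g\kappa_i\sigma a^2+O(a^2)$.
\end{itemize}
Combining these with \eqref{input} and \eqref{pulse}, we obtain
\begin{equation}\label{entrance}
\widehat w(s^*,\omega)=(\xi^2+\sigma)\,a^2\,\Upsilon(\omega)+O\big(k_{n-1}^{-1/4}kd\,a^2\big),\qquad \omega\in\cB .
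\end{equation}

\smallskip\noindent\textbf{Step 3: Amplification of the pulse.}
On the amplifier, $F=0$ and $z(s,0)=0$. Let $\omega\in\cB$ and apply Duhamel's formula to \eqref{nf}, starting at $s^*$. By \eqref{Rest} and \eqref{sq}, the source terms contribute at most
\[
C\int_{s^*}^se^{G(s)-G(s')}\big(k\|z\|^2+\|z\|_{H^1}^3\big)ds'\le CkL\theta .
\]
Moreover, $|\widehat w-\widehat\zeta|\le C\|z\|^2\le C\theta$. Since $L=d/k_{n-1}$, both errors are smaller than the amplified error in \eqref{entrance}. Hence, for $s\in[s^*,s_n]$ and $\omega\in\cB$,
\begin{equation}\label{band}
\widehat\zeta(s,\omega)=(\xi^2+\sigma)\,a^2\,T_\omega(s,s^*)\Upsilon(\omega)+O\big(k_{n-1}^{-1/4}kd\,\theta\big).
\end{equation}
By \eqref{gain}, $kd\,\theta\,|\cB|^{1/2}\le Ca^2\mathfrak m\sqrt\Lambda\le CN\sqrt\Lambda\,a_n$. Now combine \eqref{band} with \eqref{off}, \eqref{psi} and $\Theta_na^2=a_n$. We get
\begin{align}
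\|z(s_n)-(\xi^2+\sigma)a_n\psi_n\|&\le CN\sqrt\Lambda\,k_{n-1}^{-1/4}a_n+Ca_n^{3/2}\le\Lambda^{-1/4}a_n,\label{out}\\
\sup_{[s_{n+1},s_n]}\|z\|&\le CN\sqrt\Lambda\,a_n .\label{sup}
\end{align}
Estimate \eqref{out} gives the bound on $\xi'$. It also gives the third condition of Definition~\ref{def:adm}, because $\xi'a_n\psi_n$ is the orthogonal projection of $z(s_n)$ onto $\psi_n$.

\smallskip\noindent\textbf{Step 4: Admissibility of the output.}
By Lemma~\ref{lem:high} and \eqref{sup},
\[
\|z(s_n)\|_{H^3}\le C\big(k_{n+1}^7a+kKa^2+k^6N\sqrt\Lambda\,a_n\big)\le k^7a_n .
\]
Finally let $|\omega|\le2k_{n-1}/\mu$. Then $\omega\notin\cB$ and $|\omega|d\le1$. Integrate \eqref{nf} over the whole cell, using $|T_\omega|\le C$. The initial value, the seed, and the last two terms in \eqref{Rest} contribute $O(a+K^9a_n^3)=O(a_n^2)$. Therefore
\[
|\widehat z(s_n,\omega)|\le Ca_n^2+C\Big(1+|\omega|d+\int|\pb'|\,ds\Big)\sup\|z\|^2\le CN^3\Lambda a_n^2\le\Lambda^2a_n^2 .
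\]
The support condition was checked at the start of the proof.
\end{proof}

\subsection{Prescribing the unstable coordinate}\label{sec:shoot}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
Take $n_0$ so large that the preceding results hold for all $n\ge n_0$.

\paragraph{Definition of the family.}
Let $\boldsymbol\sigma=(\sigma_n)_{n\ge n_0}$ be a sequence in $[-4,0]$ with finitely many nonzero terms. Solve \eqref{side} with $F=\sum_n\sigma_nF_n$ and $z=0$ for small $s$. Call $\boldsymbol\sigma$ \emph{good} if the solution exists up to $s_{n_0}$ and, for each $n\ge n_0$, the signal $z(s_n)$ is admissible at level $n$ with coordinate $|\xi_n|\le3$. The zero sequence is good.

For $s\ge s_{n_0}$ we have $\pb=0$ and $F=0$. There \eqref{zeta} and \eqref{Nest} give $\|z(s)\|\le\|z(s_{n_0})\|+C\sup\|z\|_{H^3}^2$. By Lemma~\ref{lem:high} with $k=1$ and a continuity argument, the solution for a good sequence extends to $\overline s$, with $\|z\|_{H^3}\le Ck_{n_0}^7a_{n_0}$. By part 1 of Lemma~\ref{lem:local}, it vanishes for $0\le t\le1$ when $s$ is near $\overline s$. For these times we extend it by zero to all $s\in\R$. We then define $u$ by \eqref{back}, and let $\cU$ be the set of all such $u$.

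\paragraph{Regularity.}
In cell $n$ we have $\|z\|_{H^3}\le k_{n+1}^{25}a_n$ and $|\pb'|\le k_n$. By \eqref{side} and \eqref{yest}, the Lipschitz norms of $z$ and $y-\overline y$ on $\R\times[0,1]$ tend to zero as $n_0\to\infty$, uniformly over good sequences. In particular, $(s,t)\mapsto(X,t)$ is uniformly bi-Lipschitz. Near $x=0$ the function $u$ is the contact wave $\pb(x)r_0$, and elsewhere it is a smooth solution. Together with the H\"older bounds for \eqref{pump}, this proves part 1 for large $n_0$.

\paragraph{Splitting.}
Given a good sequence, take $m\ge n_0$ such that $\sigma_n=0$ for all $n\ge m$. Then $u=\pb(x)r_0$ for $x\le s_m$. Put
\[
q=\pb\,\mathbf 1_{[0,s_{m+1}]},\qquad v=u-qr_0,\qquad x_1=s_m^*,\qquad g=g_m .
\]
The function $v$ is a smooth solution that vanishes for $x\le x_1$. Also $|q|\le C\varepsilon_{m+1}\le c_*g_m$, and $|v|\le c_*$ if $n_0$ is large. This is part 2.

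\paragraph{The functional.}
For $u$ in the uniform closure of $\cU$, let $z^u(x,t)$ be the $z$-component of $U^{-1}(u)$. These functions are uniformly Lipschitz. Let $X^u(t)$ solve $\dot X=\lambda(z^u(X,t))$ with $X(0)=s_{n_0}$, and set
\[
\Xi(u)=a_{n_0}^{-1}\int_0^1z^u(X^u(t),t)\cdot\psi_{n_0}(t)\,dt .
\]
By Gronwall's inequality, $\Xi$ is continuous under uniform convergence. For $u\in\cU$ it equals $\xi_{n_0}$, because $z(s_{n_0},\cdot)$ is supported in $[0,1]$.

\paragraph{Resetting the coordinate.}
Let $\boldsymbol\sigma$ be good and let $W=[\frac12,3]$. Take any $m>n_0$ such that $\sigma_n=0$ for $n\ge m$. Keep all other seeds fixed and let $\sigma_m$ vary in $[-4,0]$. We use the elementary fact that a continuous function on a compact interval, whose image contains a compact interval $W'$, maps some compact subinterval onto $W'$.

Apply Proposition~\ref{prop:cell} in cell $m$ with $h=0$. By part 2 of Lemma~\ref{lem:local}, $\xi_m$ is a continuous function of $\sigma_m$. It equals $0$ at $\sigma_m=0$ and is less than $-3$ at $\sigma_m=-4$. So it maps a compact interval $I_m$ onto $-W$.

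Suppose that $\xi_{n+1}$ maps a compact interval $I_{n+1}\subset I_m$ onto $W$ or $-W$, where $n_0\le n<m$. Suppose also that the conditions for goodness hold on $I_{n+1}$ at all levels $j\ge n+1$. By Proposition~\ref{prop:cell}, $\xi_n$ is defined and continuous on $I_{n+1}$. Since $-4\le\sigma_n\le0$, it takes a value at most $\frac14+\frac1{10}$ and a value at least $9-4-\frac1{10}$. Hence it maps a compact interval $I_n\subset I_{n+1}$ onto $W$.

By downward induction, every $\xi\in W$ equals $\xi_{n_0}$ for some $\sigma_m\in I_{n_0}$, and the resulting sequence is good. Let $\widetilde u\in\cU$ be the corresponding solution.

It remains to compare the data, which have the form $U(z(x,0),\pb(x))$. Admissible signals vanish for $t\le0$. By part 3 of Lemma~\ref{lem:local}, the values $z(s,0)$ in cell $n$ therefore depend only on $\sigma_n$. Thus $\widetilde u(\cdot,0)-u(\cdot,0)$ is supported in cell $m$, where it is bounded by $Ck_{m+1}^{25}a_m$. Taking $m$ large proves part 3.
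\end{proof}

\appendix
\section{Energy Estimates for the Evolution in Space}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
For small $\delta_0$, the matrix $\cM$ has distinct eigenvalues in $(c_0,C_0)$, and $P^TP$ is a smooth symmetrizer. By \eqref{yest}, $\cM$ is Lipschitz in $(s,t)$ and $\|\cM_t\|_{H^{r-1}}\le C_r\|z\|_{H^r}$. For two functions $z,\widetilde z$, Gronwall's inequality in $t$ gives
\[
\|y-\widetilde y\|_\infty+\|y_t-\widetilde y_t\|\le C\|z-\widetilde z\|_{H^1}.
\]
These are the bounds one has when $\cM$ is a pointwise function of $z$. The classical iteration for symmetrizable quasilinear systems \cite[Chapter 2]{Ma}, with the coefficient frozen at the previous iterate, therefore applies. The iterates are bounded in $H^3$ and contract in $H^1$ on a short interval. Higher norms stay finite as long as the $H^3$ norm is at most $\delta_0$.

Part 1 is finite propagation speed for a linear hyperbolic system. For part 2, the difference of two solutions satisfies
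\[
(z-\widetilde z)_s+\cM(z-\widetilde z)_t=F-\widetilde F-(\cM-\widetilde\cM)\widetilde z_t ,
\]
and the last term is bounded in $H^1$ by $C\|z-\widetilde z\|_{H^1}$. For part 3, perform the same $H^1$ estimate on $t\le0$. On this half-line $y$ is computed from the values of $z$ on the half-line. The boundary terms at $t=0$ have the favorable sign, because the eigenvalues of $\cM$ are positive.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:high}]
Write $X_r=\|z\|_{H^r}$ and $\mathcal F=\|F\|_{H^3}$. Let $V=P(z,p)\partial_t^3z$, and let $\mathcal D=P\cM P^{-1}$, which is diagonal. By \eqref{yest},
\[
\|[\partial_t^3,\cM]z_t\|\le CX_3^2,\qquad |P_t|+|\mathcal D_t|\le CX_3,\qquad P_sP^{-1}=\pb'A(\pb)+O(kX_3+\mathcal F).
\]
Since $kX_3\le1$ and $\mathcal F\le1$, we get $V_s+\mathcal DV_t=\pb'A(\pb)V+O_{L^2}(X_3+\mathcal F)$. The matrix $A$ has zero diagonal, so
\begin{equation}\label{V}
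\frac d{ds}\|V\|^2=2\pb'(A_{12}+A_{21})\langle V_1,V_2\rangle+O(X_3^2+\mathcal FX_3).
\end{equation}

We remove the first term on the right by a lower-order correction. Let $W=\partial_t^2\zeta$. Then $\|W_t-V\|\le CX_3^2$, and by \eqref{zeta} and \eqref{Nest},
\[
\|W_s+D(\pb)W_t\|\le C(kX_2+X_3^2+\mathcal F).
\]
Integration by parts in $t$ gives
\begin{equation}\label{W}
\frac d{ds}\langle W_1,\partial_tW_2\rangle=-(\mu_1-\mu_2)(\pb)\,\langle V_1,V_2\rangle+O\big((kX_2+X_3^2+\mathcal F)X_3\big).
\end{equation}
Define
\[
\mathcal H=\|V\|^2+2\pb'\,\frac{A_{12}+A_{21}}{\mu_1-\mu_2}(\pb)\,\langle W_1,\partial_tW_2\rangle .
\]
By \eqref{V}, \eqref{W} and the bounds on $\pb'$ and $\pb''$,
\[
|\mathcal H'|\le C\big(X_3^2+k^2X_2X_3+k\mathcal FX_3\big).
\]
Interpolation gives $X_2\le X_0^{1/3}X_3^{2/3}$. Hence $k^2X_2X_3\le\delta X_3^2+C_\delta k^{12}X_0^2$ for every $\delta>0$. It follows that
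\[
X_3^2\le C(\mathcal H+Ck^{12}X_0^2),\qquad |\mathcal H'|\le C\big(X_3^2+k^{12}X_0^2+k^2\mathcal F^2\big),
\]
and $\mathcal H\le C(X_3^2+k^{12}X_0^2)$. Gronwall's inequality on an interval of length at most $\overline s$ finishes the proof.
\end{proof}

\end{document}
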